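\documentclass[12pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\def\T{\mathbb T}
\def\w{\mathcal W}
\def\Id{\mathrm{Id}}
\def\e{\varepsilon}
\def\Ci{C^\infty}

\begin{document}

\title{Local rigidity of smooth Anosov foliations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the local form of the Flaminio--Katok conjecture for smooth foliations: if a small perturbation of a hyperbolic automorphism of a torus or a nilmanifold has $\Ci$ stable and unstable foliations, then it is $\Ci$ conjugate to the automorphism. The automorphism is arbitrary, and no invariant volume, symplectic form, or connection is assumed. We treat each foliation separately and show that an explicit finite regularity of one foliation makes the conjugacy smooth along the other. This regularity is optimal for irreducible toral automorphisms with a single transverse exponent. We also show that deformations of an automorphism through Anosov diffeomorphisms with smooth foliations are trivial. The proofs rest on a rescaling estimate which turns qualitative smoothness of holonomies into uniform bounds.
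\end{abstract}

\maketitle

\section{Introduction}

In this paper we study Anosov diffeomorphisms which are close to an algebraic one and have a smooth invariant foliation. Let $N$ be a simply connected nilpotent Lie group, $\Gamma$ a lattice in $N$, and $M=\Gamma\backslash N$. The torus corresponds to $N=\mathbb R^d$. Let $L$ be an automorphism of $N$ with $L(\Gamma)=\Gamma$. We use the same letter for the induced maps of $M$ and of the Lie algebra $\mathfrak n$. We assume that $L$ is hyperbolic, so that $\mathfrak n$ is the direct sum of the contracted subalgebra $E^s$ and the expanded subalgebra $E^u$. If $N^s$ and $N^u$ are the corresponding subgroups, then the stable and unstable leaves of $L$ are $W^s(x)=xN^s$ and $W^u(x)=xN^u$.

Any $\Ci$ diffeomorphism $f$ in a small $C^1$ neighborhood of $L$ is Anosov, and structural stability gives a homeomorphism $h$ near the identity with
\begin{equation}\label{conj}
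h\circ f=L\circ h .
\end{equation}
It sends the stable and unstable foliations $\w^s$ and $\w^u$ of $f$ to $W^s$ and $W^u$. The leaves of $\w^s$ and $\w^u$ are smooth, but for a typical $f$ the transverse regularity is low. By a \emph{$C^q$ foliation} we mean one with an atlas of $C^q$ foliation charts, where a noninteger $q$ refers to the H\"older class. We call a map \emph{uniformly $\Ci$ along} a foliation if its leafwise derivatives of all orders exist and are continuous on $M$.

If $h$ is a smooth diffeomorphism, then both foliations are smooth. Flaminio and Katok \cite{FK} conjectured the converse: an Anosov diffeomorphism with smooth stable and unstable foliations is smoothly conjugate to an automorphism of an infranilmanifold. They stated this for $C^2$ foliations. Examples of de la Llave \cite[Theorem 6.3]{L} show that no fixed finite regularity suffices for all automorphisms. So the question concerns $\Ci$ foliations, or a regularity which depends on $L$. We answer it in a neighborhood of every $L$.

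\vskip.1cm

The regularities that we need are determined by the spectrum of $L$. Let $e^{-b}\le e^{-a}<1$ be the extreme moduli of the eigenvalues of $L$ on $E^s$. The characteristic polynomial of $L$ on $\mathfrak n$ has integer coefficients and constant term $\pm1$. Hence each of its irreducible factors over $\mathbb Q$ has roots on both sides of the unit circle. Let $\mu$ be the least number such that each of these factors has a root $\lambda$ with $1<|\lambda|\le e^{\mu}$. We set
\begin{equation}\label{rq}
r_s=\frac ba\qquad\text{and}\qquad q_s=\frac{b+\mu}{a},
\end{equation}
and we denote by $r_u$ and $q_u$ the same numbers for $L^{-1}$.

We begin with the result for one foliation.

\begin{theorem}[Rigidity of a smooth unstable foliation]\label{one}
Let $L$ be a hyperbolic automorphism of a nilmanifold $M$, and let $r>r_s$ and $q>q_s$. If $f$ is a $\Ci$ diffeomorphism in a sufficiently small $C^r$ neighborhood of $L$, then the following are equivalent.
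\begin{itemize}
\item[(1)] $\w^u$ is a $C^q$ foliation,
\item[(2)] $\w^u$ is a $\Ci$ foliation,
\item[(3)] $h$ is a uniformly $\Ci$ diffeomorphism along $\w^s$.
\end{itemize}
\end{theorem}

The neighborhood depends only on $L$, $r$, and $q$. In particular, (1) is a qualitative assumption: we do not bound the $C^q$ norms of the foliation charts. If $L$ has one stable exponent, then any $r>1$ can be used. If, in addition, $L$ is an irreducible toral automorphism, then the threshold $q_s$ cannot be lowered, see Section \ref{examples}.

The closest earlier results are for tori. Kalinin and Sadovskaya \cite[Theorem 1.5]{KS} obtained (3) assuming that $\w^u$ is mapped to the linear foliation by a $\Ci$ diffeomorphism. El Kacimi Alaoui and Nicolau \cite{EN} proved, under conditions on $L$, that the suspension of an invariant linear foliation is stable under perturbations \emph{of the foliation} which are $\Ci$ small. In Theorem \ref{one} the foliation is not assumed to be smoothly conjugate or smoothly close to the algebraic one. For foliations of codimension one, where one-dimensional dynamics applies, global results were obtained by Ghys \cite{Gh} on $\T^2$ and by Gu \cite{Gu} on $\T^d$.

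Applying Theorem \ref{one} to $f$ and to $f^{-1}$ gives the local form of the conjecture.

\begin{theorem}[Local rigidity of smooth splitting]\label{both}
Let $L$ be a hyperbolic automorphism of a nilmanifold $M$, and let $r>\max\{r_s,r_u\}$ and $q>\max\{q_s,q_u\}$. Let $f$ be a $\Ci$ diffeomorphism in a sufficiently small $C^r$ neighborhood of $L$. If $\w^s$ and $\w^u$ are $C^q$ foliations, then $h$ is a $\Ci$ diffeomorphism.
\end{theorem}

Smooth conjugacy was known on $\T^2$ by the work of Avez \cite{Av}, Hurder and Katok \cite{HK}, and Ghys \cite{Gh}, and for symplectic diffeomorphisms of $\T^4$ by \cite{FK}. Benoist and Labourie \cite{BL} proved it for transitive Anosov diffeomorphisms with $\Ci$ foliations which preserve a smooth symplectic form or a smooth connection. These theorems are global, but above dimension two they start from an invariant geometric structure. Theorem \ref{both} needs no such structure, and it has no irreducibility, diagonalizability, or pinching assumptions on $L$.

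It also has a consequence beyond small perturbations.

\begin{corollary}[Deformation rigidity]\label{deform}
Let $\mathcal A$ be the space of $\Ci$ Anosov diffeomorphisms of $M$ with $\Ci$ stable and unstable foliations, equipped with the $\Ci$ topology. The diffeomorphisms $\Ci$ conjugate to $L$ form an open and closed subset of $\mathcal A$. In particular, every diffeomorphism joined to $L$ by a path in $\mathcal A$ is $\Ci$ conjugate to $L$.
\end{corollary}

\begin{remark}[Scope of the results]
An affine Anosov map of an infranilmanifold lifts to a finite cover which is a nilmanifold, and there it is conjugate to an automorphism by a translation. Perturbations lift as well, so the theorems hold near every algebraic Anosov diffeomorphism. We do not prove the global conjecture, and we do not know whether $C^1$ closeness would suffice in Theorems \ref{one} and \ref{both}.
\end{remark}

\noindent{\bf Holonomies and rescaling.}
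We write the unstable holonomies in normal form coordinates on the stable leaves, and we obtain translations as limits of holonomies along dense leaves. This technique appears in \cite{FKS,KS}, where the holonomies are first shown to be polynomial. Those arguments use holonomies along neutral or contracted directions, and they do not apply to an expanded one. Instead we use that the holonomies along a central unstable direction remain $C^0$ close to the identity for all lengths. We stretch such a holonomy by $L^n$, cut it into shorter ones, and rescale. The rescaling gains more in the highest derivative than is lost in the composition. So a bound for length $t$ gives the same bound for length $2t$, and the induction can start at an arbitrarily small $t$. We then average the coordinates over a central subgroup, in the manner of Bochner's linearization, and pass to the quotient.

\vskip.2cm
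\noindent{\bf Structure of the paper.}
Section \ref{ex+quot} contains examples and the algebraic setup, and Section \ref{prelim} collects the analytic tools. The main technical result is stated and proved in Section \ref{atlases}. We deduce Theorem \ref{one} in Section \ref{proof one}, and Theorem \ref{both} and Corollary \ref{deform} in Section \ref{proof both}.

\section{Examples and central quotients}\label{ex+quot}

\subsection{Examples}\label{examples} $\;$

\noindent{\bf (i)} Let $L$ be a toral automorphism with irreducible characteristic polynomial and $a=b$. Then $\mu$ is its smallest positive exponent and $q_s=1+\mu/a$. Let $1<q<q_s$. For every $f$ sufficiently $C^1$ close to $L$ we have, in a suitable metric,
$$
\|Df|_{T\w^s}\|\cdot\|Df^{-1}|_{T\w^u}\|\cdot\|Df^{-1}\|^{q}<1 .
$$
So $\w^u$ is $C^q$ by the $C^r$ section theorem \cite{HPS}. If the perturbation changes the stable Jacobian at the fixed point $0$, then (3) fails. Thus $q_s$ is the exact threshold in Theorem \ref{one} for such $L$.

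\vskip.1cm
\noindent{\bf (ii)} Let $L$ be an automorphism of $\T^3$ with characteristic polynomial $t^3-t-1$. Its stable eigenvalues are complex conjugate, so $r_s=r_u=1$, $q_s=3$, and $q_u=3/2$. Hence a $C^{1+\e}$ small perturbation with $C^{3+\e}$ foliations is smoothly conjugate to $L$. Now take $f(x)=Lx+\phi(x)$, where $\phi:\T^3\to E^s$ is $\Ci$ small, $\phi(0)=0$, and $|\det D_0f|\ne1$. Then $\w^s$ is linear and $\w^u$ is $C^{3-\e}$ by (i), but $f$ is not $C^1$ conjugate to any automorphism. So the threshold in Theorem \ref{both} is exact here as well.

\vskip.1cm
\noindent{\bf (iii)} For the Borel--Smale automorphism of a six-dimensional nilmanifold, with eigenvalues $\lambda^{\pm1},\lambda^{\pm2},\lambda^{\pm3}$ for a quadratic unit $\lambda$, Theorem \ref{both} applies with $r>3$ and $q>6$.

\subsection{Central quotients}\label{quot}
We fix a Euclidean norm on $E^s$ with $\|L|_{E^s}\|<1$. We write $B_R$ for the closed ball of radius $R$ about $0$, and $S_z$ for the translation by $z$. The product map $N^s\times N^u\to N$ is a diffeomorphism. So for $g\in N$ the equation
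$$
g\,\exp(\tau_g(v))\,N^u=\exp(v)\,N^u
$$
defines a diffeomorphism $\tau_g$ of $E^s$, which is smooth in $(g,v)$. It is the holonomy of $W^u$ from $W^s(x)$ to $W^s(xg)$ in exponential coordinates.

Suppose that $N$ is nontrivial. Then $\Gamma$ meets the center of $N$ in a lattice \cite[Chapter II]{R}. Among the nontrivial connected $L$-invariant central subgroups which meet $\Gamma$ in a lattice we choose a minimal one, $Z$, and identify it with its Lie algebra. The torus $\T=Z/(\Gamma\cap Z)$ acts freely on $M$. The quotient $\bar M=M/\T$ is a nilmanifold for the group $N/Z$, and $L$ induces a hyperbolic automorphism $\bar L$ of $\bar M$. In passing from $L$ to $\bar L$, the number $a$ does not decrease, and $b$ and $\mu$ do not increase.

By minimality, the characteristic polynomial of $L|_Z$ is irreducible. Hence $Z^s=Z\cap E^s$ is nonzero, and there is a nonzero $L$-invariant subspace $V\subset Z\cap E^u$ on which the spectral radius of $L$ is at most $e^\mu$. We fix a norm on $V$. The closure of the image of $V$ in $\T$ is an invariant subtorus, so by minimality
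\begin{equation}\label{dense}
\text{the image of $V$ is dense in $\T$.}
\end{equation}
Since $Z$ is central, for $u\in V$, $z\in Z^s$, and $g\in N$ we have
\begin{equation}\label{tau}
\tau_u=\Id,\qquad \tau_{-z}=S_z,\qquad \tau_g\circ S_z=S_z\circ\tau_g .
\end{equation}
Let $E'$ be the orthogonal complement of $Z^s$ in $E^s$, and let $\pi:E^s\to Z^s$ and $\pi':E^s\to E'$ be the orthogonal projections. We identify $E'$ with the stable space of $\bar L$. Then $\|\bar L|_{E'}\|<1$, and
$$
\pi'\circ L=\bar L\circ\pi',\qquad \pi'\circ\tau_g=\bar\tau_g\circ\pi',
$$
where $\bar\tau_g$ is the holonomy defined by the image of $g$ in $N/Z$.

\section{Preliminaries on H\"older norms and normal forms}\label{prelim}

\subsection{H\"older norms}
Let $p>1$ be a noninteger. For a map $F$ on $B_R$ we denote by $[F]_{p,R}$ the H\"older constant of $D^{\lfloor p\rfloor}F$ with exponent $p-\lfloor p\rfloor$, and by $\|F\|_{p,R}\ge [F]_{p,R}$ the full $C^p$ norm. The seminorm vanishes on affine maps. We use the following standard facts.
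\begin{itemize}
\item[(H1)] $\|F\|_{p,R}\le C\,(\|F\|_{C^0}+[F]_{p,R})$. A family which is bounded in $C^q$ for some $q>p$ and tends to $0$ uniformly also tends to $0$ in $C^p$.
\item[(H2)] If $G(B_R)\subset B_{R'}$, then $\|F\circ G\|_{p,R}\le C\|F\|_{p,R'}$, where $C$ depends on $G$ only through an upper bound for $\|G\|_{p,R}$.
\item[(H3)] If $R'<R$ and $\|G-\Id\|_{p,R}$ is small, then $G$ is injective, $G^{-1}$ is defined on $B_{R'}$, and $\|G^{-1}-\Id\|_{p,R'}\le C\|G-\Id\|_{p,R}$.
\item[(H4)] A bound on $\|\cdot\|_{p,R}$ passes to uniform limits, and hence to averages of families which are continuous in the $C^0$ topology.
\end{itemize}
A family of maps is \emph{uniformly $C^p$ near $0$} if it is bounded in $C^p(B_\sigma)$ for some $\sigma>0$.

We also use Journ\'e's lemma \cite{J}: a continuous function on an open subset of $M$ which is uniformly $\Ci$ along both $\w^s$ and $\w^u$ is $\Ci$.

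\subsection{Normal forms}
Non-stationary polynomial normal forms were introduced by Guysinsky and Katok \cite{GK}. We need the following case of a theorem of Kalinin.

\begin{theorem}[{\cite[Theorem 4.3 and Corollary 4.4]{K}}]\label{NF}
For any noninteger $r>r_s$ there is $\e>0$ with the following property. Let $T$ be a homeomorphism of a compact metric space $X$. Let $F_x:B_1\to E^s$, $x\in X$, be a family of maps, continuous in the $C^r$ topology, with $F_x(0)=0$ and $\|F_x-L\|_{C^1}<\e$. Then there are $\sigma>0$, a family of embeddings $\varphi_x:B_\sigma\to E^s$ with $\varphi_x(0)=0$, continuous in the $C^1$ topology, and a continuous family of polynomial maps $Q_x$ of degree at most $r_s$ such that
$$
\varphi_{Tx}\circ F_x=Q_x\circ\varphi_x .
$$
If over a closed invariant set $Y\subset X$ the family $F_x$ is continuous in the $\Ci$ topology, then so is the family $\varphi_x$, $x\in Y$.
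\end{theorem}

The closeness to $L$ gives the narrow spectrum required in \cite{K}. The last statement follows from the uniqueness in \cite[Theorem 4.3(2)]{K}: over $Y$, the maps $\varphi_x$ differ from the $\Ci$ coordinate changes of \cite[Corollary 4.4]{K} by a continuous family of polynomials.

\section{Regularity of almost algebraic atlases}\label{atlases}

The next definition describes the smooth structure transverse to $\w^u$ after it is carried by $h$ to the algebraic model.

\begin{definition}\label{atlas}
Let $q>1$ be a noninteger and let $0<\delta<R/10$. A \emph{$(q,\delta,R)$-atlas} for $L$ is a family of injective maps $\psi_x:B_{3R}\to E^s$, $x\in M$, such that $\psi_x(v)$ is continuous in $(x,v)$ and
\begin{itemize}
\item[(A1)] $|\psi_x(v)-v|\le\delta$ for all $x$ and $v$,
\item[(A2)] the maps $P_x=\psi_{Lx}\circ L\circ\psi_x^{-1}$ satisfy $\|P_x-L\|_{q,2R}\le\delta$,
\item[(A3)] the maps $H_{x,g}=\psi_{xg}\circ\tau_g\circ\psi_x^{-1}$, with $x\in M$ and $g$ in some neighborhood of the identity in $N$, form a bounded set in $C^q(B_{2R})$.
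\end{itemize}
\end{definition}

By (A1) and Brouwer's fixed point theorem, the image of $\psi_x$ contains $B_{3R-\delta}$. On this ball $\psi_x^{-1}$ is $\delta$-close to the identity, so the maps in (A2) and (A3) are well defined. Neither the neighborhood nor the bound in (A3) is prescribed. As $g$ tends to the identity, $H_{x,g}\to\Id$ uniformly. Hence, by (H1), for every noninteger $\nu\in(1,q)$,
\begin{equation}\label{start}
\sup_{x\in M}\,\|H_{x,g}-\Id\|_{\nu,2R}\to0\quad\text{as $g$ tends to the identity.}
\end{equation}

\begin{theorem}[Regularity of atlases]\label{main}
Let $q>p>q_s$ be nonintegers and let $R>0$. There is $\delta>0$ such that for every $(q,\delta,R)$-atlas the family $\psi_x$ is uniformly $C^p$ near $0$, and each $D_0\psi_x$ is invertible.
\end{theorem}

The proof uses a linear counterpart of this statement, in which no smallness is needed.

\begin{proposition}\label{linear}
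Let $c>0$, and let $A$ be a linear map of a finite-dimensional space $W$ whose eigenvalues have moduli at least $e^{-c}$. Let $p>\max\{1,(c+\mu)/a\}$ be a noninteger. Let $\beta_x:B_R\to W$, $x\in M$, be such that $\beta_x(v)$ is continuous in $(x,v)$. Suppose that the families
\begin{equation}\label{lin hyp}
\beta_{Lx}\circ L-A\,\beta_x\qquad\text{and}\qquad \beta_{xg}\circ\tau_g-\beta_x,
\end{equation}
with $x\in M$ and $g$ in a neighborhood of the identity, are uniformly $C^p$ near $0$. Then so is the family $\beta_x$.
\end{proposition}

\begin{proof}
We use induction on $\dim N$. There is nothing to prove for the trivial group. Otherwise we take $Z$, $\T$, and $V$ from Section \ref{quot}. Let the families \eqref{lin hyp} be bounded in $C^p(B_\sigma)$, and set
$$
\omega(t)=\sup\,\{\,[\beta_{xu}-\beta_x]_{p,\sigma}:\ x\in M,\ u\in V,\ |u|\le t\,\}.
$$
Since $\tau_u=\Id$, this is finite for small $t$. Also, $\omega(mt)\le m\,\omega(t)$ for $m\in\mathbb N$, so $\omega$ is finite everywhere. Iterating the first assumption gives constants $C_n$ with
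$$
\|\beta_x-A^{-n}\beta_{L^nx}\circ L^n\|_{p,\sigma}\le C_n\quad\text{for all }x .
$$
We apply this at $x$ and at $xu$. With $m_n=\lceil\,\|L^n|_V\|\,\rceil$ we obtain
$$
\omega(t)\le\|A^{-n}\|\cdot\|L^n|_{E^s}\|^p\,m_n\,\omega(t)+2C_n .
$$
Since $c-pa+\mu<0$, we can fix $n$ for which the coefficient of $\omega(t)$ is at most $1/2$. Then $\omega(t)\le4C_n$ for all $t$. By (H1), (H4), and \eqref{dense}, the family $\beta_{xw}-\beta_x$, $w\in\T$, is bounded in $C^p(B_\sigma)$. We combine this with the second assumption for $g=-z$, $z\in Z^s$. It follows that for some $\e>0$ the maps
\begin{equation}\label{lin diff}
\beta_{xw}\circ S_z-\beta_x,\qquad x\in M,\quad w\in\T,\quad z\in Z^s,\quad |z|\le2\e,
\end{equation}
are bounded in $C^p(B_\e)$.

Let $\rho$ be a smooth function on $Z^s$ with integral $1$ and support in the $\e$-ball. For $v\in B_\e$ we define
$$
\bar\beta_x(v)=\int_\T\int_{Z^s}\rho(\pi v+z)\,\beta_{xw}(v+z)\,dz\,dw,
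$$
where $dw$ is the Haar probability measure. The difference $\bar\beta_x-\beta_x$ is the integral of the maps \eqref{lin diff} against the smooth weight $\rho(\pi v+z)$, so it is uniformly $C^p$ near $0$. Therefore $\bar\beta$ also satisfies the assumption \eqref{lin hyp}. The substitution $\zeta=\pi v+z$ shows that $\bar\beta_x(v)$ depends only on $\pi'v$ and on the $\T$-orbit of $x$. So the inductive hypothesis for $\bar L$ applies to $\bar\beta$. Thus $\bar\beta$, and hence $\beta$, is uniformly $C^p$ near $0$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
We again use induction on $\dim N$, starting from the trivial group, and we keep the notation of Section \ref{quot}. We fix a noninteger $\nu$ with $p<\nu<q$. For $x,y\in M$ and $z\in Z^s$ with $|z|\le R/2$ we define on $B_{2R}$
$$
K^z_{x,y}=\psi_y\circ S_z\circ\psi_x^{-1}\qquad\text{and}\qquad K_{x,y}=K^0_{x,y}.
$$
By (A1), for all such $x$, $y$, and $z$,
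\begin{equation}\label{C0}
\|K^z_{x,y}-S_z\|_{C^0}\le2\delta .
\end{equation}
The main step is to replace $C^0$ by $C^\nu$ when $y$ is in the $\T$-orbit of $x$.

\begin{lemma}\label{key}
For every $\eta>0$ there is $\delta>0$ such that every $(q,\delta,R)$-atlas satisfies
$$
\|K^z_{x,xw}-S_z\|_{\nu,R/4}\le\eta\quad\text{for all }x\in M,\ w\in\T,\ z\in Z^s\text{ with }|z|\le R/2 .
$$
\end{lemma}

\begin{proof}
The constants below do not depend on the atlas or on $\delta$. Only those with the subscript $n$ depend on $n$.

\vskip.1cm
{\it Rescaling.} Let $n$ satisfy $\|L^n|_{E^s}\|\le1/4$, and put
$$
\theta_n=\|L^{-n}|_{E^s}\|\cdot\|L^n|_{E^s}\|^\nu .
$$
We assume that $\delta$ is small in terms of $n$. Then $P_x(B_{2R})\subset B_{2R}$, and by (A2) and (H2) the maps
$$
G_x=L^{-n}\circ\psi_{L^nx}\circ L^n\circ\psi_x^{-1}=L^{-n}\circ P_{L^{n-1}x}\circ\dots\circ P_x
$$
satisfy $\|G_x-\Id\|_{\nu,2R}\le C_n\delta$. By (H3), a bound of the same form holds for $G_x^{-1}$ on $B_{7R/4}$. We write
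$$
K=K^z_{x,y},\qquad K'=K^{L^nz}_{L^nx,\,L^ny},\qquad \tilde K=L^{-n}\circ K'\circ L^n .
$$
The definitions give $G_y\circ K=\tilde K\circ G_x$ on $B_R$. Since $L^n(B_{2R})\subset B_{R/2}$, on $B_{2R}$ we have
$$
[\tilde K]_{\nu,2R}\le\theta_n\,[K']_{\nu,R/2}\qquad\text{and}\qquad\|\tilde K-S_z\|_{C^0}\le2\delta\,\|L^{-n}|_{E^s}\|,
$$
where the second bound comes from \eqref{C0}. In particular, $\tilde K\circ G_x$ maps $B_R$ into $B_{7R/4}$, and on $B_R$
$$
K-S_z=(G_y^{-1}-\Id)\circ\tilde K\circ G_x+(\tilde K-S_z)\circ G_x+(G_x-\Id).
$$
We apply (H1) to $\tilde K-S_z$ and (H2) to the first two terms. This gives $C_1\ge1$ and $C_n'$ such that
\begin{equation}\label{zoom}
\text{if }\ \theta_n[K']_{\nu,R/2}\le1,\ \text{ then }\ \|K-S_z\|_{\nu,R}\le C_1\theta_n\,[K']_{\nu,R/2}+C_n'\delta .
\end{equation}

\vskip.1cm
{\it Choice of constants.} By (H2) there is $C_0\ge1$ such that
\begin{equation}\label{comp}
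\|F\circ G\|_{\nu,R/2}\le C_0\|F\|_{\nu,R}
\end{equation}
whenever $G(B_{R/2})\subset B_R$ and $\|G-\Id\|_{\nu,R/2}\le1$. Since $\nu>q_s$, we have $\mu+b-\nu a<0$. So we can fix $n$ as above for which
\begin{equation}\label{choice}
C_0C_1\,m\,\theta_n\le1/2,\qquad\text{where } m=\lceil\,2\|L^n|_V\|\,\rceil\ge2 .
\end{equation}
Next we take any $\eta_0\in(0,1/(C_0m)]$, and then $\delta$ so small that $C_n'\delta\le\eta_0/2$. Now \eqref{zoom} and \eqref{choice} yield
\begin{equation}\label{gain}
[K']_{\nu,R/2}\le C_0m\,\eta_0\quad\Longrightarrow\quad\|K-S_z\|_{\nu,R}\le\eta_0 .
\end{equation}

\vskip.1cm
{\it Unstable direction.} For $t>0$ consider the statement
\begin{equation}\label{It}
\|K_{x,xu}-\Id\|_{\nu,R}\le\eta_0\quad\text{for all }x\in M\text{ and }u\in V\text{ with }|u|\le t .
\end{equation}
By \eqref{tau} we have $K_{x,xu}=H_{x,u}$. So by \eqref{start} the statement holds for some $t>0$, which depends on the atlas. We show that if it holds for $t$, then it holds for $2t$.

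Let $u\in V$ with $|u|\le t$, and let $x_j=x\,(ju)$. By \eqref{C0}, $K_{x,x_j}$ maps $B_{R/2}$ into $B_R$, and on $B_{R/2}$
$$
K_{x,x_{j+1}}-K_{x,x_j}=(K_{x_j,x_{j+1}}-\Id)\circ K_{x,x_j}.
$$
Using \eqref{comp} and $C_0m\eta_0\le1$, we get inductively $\|K_{x,x_j}-\Id\|_{\nu,R/2}\le C_0j\,\eta_0$ for $j\le m$. Thus
$$
[K_{x,xu}]_{\nu,R/2}\le C_0m\,\eta_0\quad\text{for all }x\in M\text{ and }u\in V\text{ with }|u|\le mt .
$$
If $|u|\le2t$, then $|L^nu|\le mt$. So \eqref{gain} with $y=xu$ and $z=0$ gives \eqref{It} for $2t$. Hence \eqref{It} holds for all $t$. By \eqref{dense} and (H4),
\begin{equation}\label{torus}
\|K_{x,xw}-\Id\|_{\nu,R}\le\eta_0\quad\text{for all }x\in M\text{ and }w\in\T .
\end{equation}

\vskip.1cm
{\it Stable direction.} Let $z\in Z^s$ be small and let $y=x\,(-z)$. By \eqref{tau},
$$
K^z_{x,x}=K_{y,x}\circ H_{x,-z}=(K_{y,x}-\Id)\circ H_{x,-z}+H_{x,-z}\quad\text{on }B_{R/2}.
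$$
By \eqref{start}, \eqref{comp}, and \eqref{torus}, there is $t>0$ such that
\begin{equation}\label{stable}
[K^z_{x,x}]_{\nu,R/2}\le C_0m\,\eta_0\quad\text{for all }x\in M\text{ and }z\in Z^s\text{ with }|z|\le t .
\end{equation}
Since $|L^nz|\le|z|/4$, \eqref{gain} and \eqref{stable} give $\|K^z_{x,x}-S_z\|_{\nu,R}\le\eta_0$ for $|z|\le\min\{4t,R/2\}$. This implies \eqref{stable} on the larger ball. After finitely many steps we have $\|K^z_{x,x}-S_z\|_{\nu,R}\le\eta_0$ for all $|z|\le R/2$.

Finally, $K^z_{x,x}$ maps $B_{R/4}$ into $B_R$, and $K^z_{x,xw}=K_{x,xw}\circ K^z_{x,x}$. By \eqref{torus} and (H2), $\|K^z_{x,xw}-S_z\|_{\nu,R/4}\le C\eta_0$. Since $\eta_0$ can be taken arbitrarily small, the lemma follows.
\end{proof}

We now modify the atlas so that it descends to $\bar M$. In the rest of the proof, ``close'' means that the distance tends to $0$ with $\delta$, uniformly in $x$ and in the atlas.

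Let $\sigma=R/10$. Let $\rho\ge0$ be a smooth even function on $Z^s$ with integral $1$ and support in the $\sigma$-ball. For $v\in B_{2\sigma}$ we set
\begin{equation}\label{avg}
\hat\psi_x(v)=\frac{\displaystyle\iint\rho\big(\pi\psi_{xw}(v+z)\big)\,\big(\pi'\psi_{xw}(v+z)-z\big)\,dz\,dw}{\displaystyle\iint\rho\big(\pi\psi_{xw}(v+z)\big)\,dz\,dw},
\end{equation}
where the integrals are over $w\in\T$ and $z\in Z^s$ with $|z|\le R/2$. If $\psi_{xw}(v+z)$ is replaced by $v+z$, then the denominator equals $1$ and the numerator equals $v$. So $\hat\psi_x$ is well defined and $C^0$ close to the identity. It has two further properties.

First, the map $J_x=\hat\psi_x\circ\psi_x^{-1}$ on $B_\sigma$ is given by \eqref{avg} with $K^z_{x,xw}(v)$ in place of $\psi_{xw}(v+z)$. By Lemma \ref{key}, (H4), and smoothness of $\rho$, it is close to the identity in $C^\nu(B_\sigma)$. In particular, $\hat\psi_x=J_x\circ\psi_x$ is injective on $B_{\sigma/2}$.

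Second, the integrands vanish unless $|\pi v+z|\le\sigma+\delta$, and this inequality implies $|z|<R/2$. So we can substitute $\zeta=\pi v+z$ and integrate over $|\zeta|\le\sigma+\delta$. This gives
\begin{equation}\label{triang}
\hat\psi_x(v)=\bar\psi_x(\pi'v)+\pi v+\beta_x(\pi'v),
\end{equation}
where $\bar\psi_x$ takes values in $E'$ and $\beta_x$ takes values in $Z^s$. Both are jointly continuous and depend only on the $\T$-orbit of $x$, so they are families over $\bar M$. The map $\bar\psi_x$ is $C^0$ close to the identity, and $\beta_x$ is $C^0$ close to $0$.

Let $\bar R=\sigma/10$. For $v\in E'$ with $|v|\le3\bar R$, formula \eqref{triang} gives
\begin{equation}\label{section}
\hat\psi_x(v-\beta_x(v))=\bar\psi_x(v),
\end{equation}
and hence $\bar\psi_x$ is injective on this ball. Consider on $B_{2\bar R}$ the maps
$$
\begin{aligned}
\hat P_x&=\hat\psi_{Lx}\circ L\circ\hat\psi_x^{-1}=J_{Lx}\circ P_x\circ J_x^{-1},\\
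\hat H_{x,g}&=\hat\psi_{xg}\circ\tau_g\circ\hat\psi_x^{-1}=J_{xg}\circ H_{x,g}\circ J_x^{-1}.
\end{aligned}
$$
By (H2) and (H3), $\hat P_x$ is $C^\nu$ close to $L$, and the maps $\hat H_{x,g}$ are bounded in $C^\nu$ for $g$ near the identity. Let $v\in E'$ satisfy $|\bar\psi_x(v)|\le2\bar R$. Using \eqref{section}, \eqref{triang}, and \eqref{tau} we compute
\begin{equation}\label{components}
\begin{aligned}
\hat P_x(\bar\psi_x(v))&=\bar\psi_{Lx}(\bar Lv)+\big(\beta_{Lx}(\bar Lv)-L\beta_x(v)+\pi Lv\big),\\
\hat H_{x,g}(\bar\psi_x(v))&=\bar\psi_{xg}(\bar\tau_gv)+\big(\beta_{xg}(\bar\tau_gv)-\beta_x(v)+\pi\tau_g(v)\big).
\end{aligned}
\end{equation}
In each line the first term lies in $E'$ and the second lies in $Z^s$.

The $E'$ components show that the maps in (A2) and (A3) for the family $\bar\psi$ are the restrictions of $\pi'\circ\hat P_x$ and $\pi'\circ\hat H_{x,g}$ to $E'$. Thus $\bar\psi$ is a $(\nu,\bar\delta,\bar R)$-atlas for $\bar L$, where $\bar\delta\to0$ as $\delta\to0$. For small $\delta$ the inductive hypothesis applies with the exponents $\nu>p$. So $\bar\psi_x$ is uniformly $C^p$ near $0$, with invertible derivative at $0$.

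It follows that the left sides of \eqref{components} are uniformly $C^p$ near $0$. The terms $\pi Lv$ and $\pi\tau_g(v)$ are smooth. Hence the $Z^s$ components show that $\beta$ satisfies the assumptions of Proposition \ref{linear} on $\bar M$, with $A=L|_{Z^s}$ and $c=b$. Therefore $\beta_x$ is uniformly $C^p$ near $0$. By \eqref{triang}, $\hat\psi_x$ is uniformly $C^p$ near $0$, and $D_0\hat\psi_x$ is block triangular with invertible diagonal blocks. Since $\psi_x=J_x^{-1}\circ\hat\psi_x$ near $0$, Theorem \ref{main} is proved. \qed

\section{Proof of Theorem \ref{one}}\label{proof one}

The implication (2)$\implies$(1) is trivial.

\vskip.1cm
{\bf (3)$\implies$(2).} Locally, $W^u$ is given by the fibers of a $\Ci$ submersion $\xi$. The map $\xi\circ h$ is constant on local leaves of $\w^u$ and is a uniformly $\Ci$ local diffeomorphism along $\w^s$. By Journ\'e's lemma it is a $\Ci$ submersion, and its fibers are the local leaves of $\w^u$.

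\vskip.1cm
{\bf (1)$\implies$(3).} It suffices to take a sequence of $\Ci$ diffeomorphisms $f_k$ which satisfy (1) and converge to $L$ in $C^r$, and to prove (3) for all large $k$. Decreasing $q$, we may assume that it is finite and not an integer. We fix a noninteger $p$ with $q_s<p<q$. Since $p>b/a$, we can choose the norm on $E^s$ and a number $\kappa$ so that
\begin{equation}\label{kappa}
\|L|_{E^s}\|<\kappa<1\qquad\text{and}\qquad\|L^{-1}|_{E^s}\|\,\kappa^p<1 .
\end{equation}
We scale the norm so that $B_1$ is small enough for the local constructions below.

\vskip.1cm
{\it Coordinates on stable leaves.} Let $h_k$ be the conjugacy \eqref{conj} for $f_k$. Then $h_k\to\Id$ uniformly. For large $k$ and $x\in M$, the local stable manifold of $f_k$ at $h_k^{-1}(x)$ is parametrized by
$$
i_{k,x}(v)=h_k^{-1}(x)\,\exp(v)\,\exp(s_{k,x}(v)),\qquad v\in B_1,
$$
where $s_{k,x}:B_1\to E^u$ and $s_{k,x}(0)=0$. We replace $r$ by a slightly smaller noninteger, still greater than $r_s$. By the stable manifold theorem \cite{HPS}, for each $k$ the family $s_{k,x}$ is continuous in the $\Ci$ topology, and $s_{k,x}\to0$ in $C^r$ uniformly in $x$. We define the maps $F_{k,x}$ and $h_{k,x}$ from $B_1$ to $E^s$ by
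$$
f_k\circ i_{k,x}=i_{k,Lx}\circ F_{k,x}\qquad\text{and}\qquad h_k(i_{k,x}(v))=x\exp(h_{k,x}(v)).
$$
Both fix $0$. Uniformly in $x$, we have $F_{k,x}\to L$ in $C^r$ and $h_{k,x}\to\Id$ in $C^0$. The maps $h_{k,x}$ are injective and jointly continuous, and
\begin{equation}\label{local conj}
h_{k,Lx}\circ F_{k,x}=L\circ h_{k,x}.
\end{equation}

\vskip.1cm
{\it Construction of an atlas.} We need normal forms which converge as $k\to\infty$, so we apply Theorem \ref{NF} to the whole sequence at once. For a large $k_0$ we take
$$
X=\{k_0,k_0+1,\dots,\infty\}\times M,\qquad T=\Id\times L,\qquad F_{\infty,x}=L,
$$
where the first factor of $X$ is the one-point compactification. We obtain embeddings $\varphi_{k,x}:B_\sigma\to E^s$ and polynomials $Q_{k,x}$. For each $k\le\infty$ the family $\varphi_{k,x}$ is continuous in the $\Ci$ topology. Also, $\varphi_{k,x}\to\varphi_{\infty,x}$ uniformly. Since the degrees are bounded, $Q_{k,x}\to Q_{\infty,x}$ in every $C^j$ norm on compact sets, uniformly in $x$.

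We fix $R<\sigma/5$ and define, for large $k$,
$$
\Phi_{k,x}=\varphi_{\infty,x}^{-1}\circ\varphi_{k,x}\ \text{ on }B_{4R},\qquad \psi_{k,x}=\Phi_{k,x}\circ h_{k,x}^{-1}\ \text{ on }B_{3R}.
$$
The maps $\psi_{k,x}$ are injective and jointly continuous, they fix $0$, and they converge uniformly to the identity. By \eqref{local conj},
$$
\psi_{k,Lx}\circ L\circ\psi_{k,x}^{-1}=\varphi_{\infty,Lx}^{-1}\circ Q_{k,x}\circ\varphi_{\infty,x}.
$$
The right side converges to $\varphi_{\infty,Lx}^{-1}\circ Q_{\infty,x}\circ\varphi_{\infty,x}=L$ in every $C^j(B_{2R})$, uniformly in $x$. So for any given $\delta$, conditions (A1) and (A2) hold for large $k$. Next,
$$
\psi_{k,xg}\circ\tau_g\circ\psi_{k,x}^{-1}=\Phi_{k,xg}\circ\big(h_{k,xg}^{-1}\circ\tau_g\circ h_{k,x}\big)\circ\Phi_{k,x}^{-1}.
$$
Since $h_k$ maps the unstable foliation of $f_k$ to $W^u$, the map in parentheses is the local unstable holonomy of $f_k$, written in the charts $i_{k,x}$ and $i_{k,xg}$. For a fixed $k$ and $g$ near the identity, these maps are bounded in $C^q$ by (1) and compactness of $M$. This gives (A3).

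Thus Theorem \ref{main} applies for all large $k$. We fix such a $k$ for which also $\|DF_{k,x}\|\le\kappa$ on $B_1$, and we drop it from the notation. The derivative $D_0\psi_x$ is invertible, and it is continuous in $x$ by (H1). So, by the inverse function theorem, the family $h_x=\psi_x^{-1}\circ\Phi_x$ is uniformly $C^p$ near $0$, with invertible derivative at $0$.

\vskip.1cm
{\it From $C^p$ to $\Ci$.} This step is a standard bootstrap, cf.\ \cite{L,K}. Let $d=\lfloor p\rfloor$, and let $\Theta_x$ be the Taylor polynomial of $h_x$ at $0$ of degree $d$. It is continuous in $x$, and $|h_x(v)-\Theta_x(v)|\le C|v|^p$. Put
$$
F_x^n=F_{L^{n-1}x}\circ\dots\circ F_x\qquad\text{and}\qquad\Delta_x=L^{-1}\circ\Theta_{Lx}\circ F_x-\Theta_x .
$$
By \eqref{local conj} we have $h_x=L^{-n}\circ h_{L^nx}\circ F^n_x$. Together with \eqref{kappa} this gives, on $B_1$,
\begin{equation}\label{series}
h_x=\lim_{n\to\infty}L^{-n}\circ\Theta_{L^nx}\circ F_x^n=\Theta_x+\sum_{n=0}^\infty L^{-n}\circ\Delta_{L^nx}\circ F^n_x .
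\end{equation}
The family $\Delta_x$ is continuous in the $\Ci$ topology, and by \eqref{local conj} its derivatives of orders $0,\dots,d$ vanish at $0$.

For every $j$ we have $\|F_x^n\|_{C^j}\le C_j\kappa^n$. This is clear for $j=1$. For $j\ge2$ it follows by induction on $j$, since the chain rule gives
$$
\|D^jF_x^{n+1}\|\le\kappa\,\|D^jF^n_x\|+C\kappa^{2n}.
$$
A derivative of $\Delta_{L^nx}\circ F_x^n$ is a sum of terms in which $(D^i\Delta_{L^nx})\circ F_x^n$ is applied to $i$ derivatives of $F_x^n$. Each such term is at most a constant times
$$
\kappa^{n\max\{d+1-i,\,0\}}\,\kappa^{ni}\le\kappa^{n(d+1)}\le\kappa^{np}.
$$
By \eqref{kappa}, the series \eqref{series} converges in every $C^j$ norm, uniformly in $x$. So $h$ is uniformly $\Ci$ along $\w^s$. Every point of $M$ is the center of a chart $i_x$, and hence the derivative of $h$ along $\w^s$ is invertible everywhere. This proves (3). \qed

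\section{Proofs of Theorem \ref{both} and Corollary \ref{deform}}\label{proof both}

\subsection{Proof of Theorem \ref{both}}
If $f$ is $C^r$ close to $L$, then $f^{-1}$ is $C^r$ close to $L^{-1}$. Applying Theorem \ref{one} to both, we see that $h$ is a uniformly $\Ci$ diffeomorphism along $\w^s$ and along $\w^u$. By Journ\'e's lemma, $h$ is $\Ci$. Its derivative maps $T\w^s$ and $T\w^u$ isomorphically onto $TW^s$ and $TW^u$, so $h$ is a diffeomorphism. \qed

\subsection{Proof of Corollary \ref{deform}}
Suppose that $f=h^{-1}\circ L\circ h$ for a $\Ci$ diffeomorphism $h$. Then Theorem \ref{both} applies to $h\circ f'\circ h^{-1}$ for all $f'\in\mathcal A$ near $f$. This gives openness.

Now let $f_k\to f$ in $\mathcal A$, with each $f_k$ smoothly conjugate to $L$. Structural stability of $f$ gives homeomorphisms $h_k\to h$ with $h_k\circ f_k=L\circ h_k$ and $h\circ f=L\circ h$. A homeomorphism commuting with $L$ is affine \cite{W}, so each $h_k$ is a $\Ci$ diffeomorphism.

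Using a metric adapted to $f$, we parametrize the local stable manifold of $f_k$ at $y$ by a ball of fixed small radius in its tangent space. In these charts $f_k$ is given by maps $F_{k,y}$ which fix $0$, satisfy $\|DF_{k,y}\|\le\kappa<1$, and are bounded in every $C^j$, uniformly in $y$ and large $k$. With exponential coordinates on $W^s(h_k(y))$, the conjugacy $h_k$ is given by uniformly bounded maps $h_{k,y}$ with
$$
h_{k,y}=L^{-1}\circ h_{k,f_k(y)}\circ F_{k,y}.
$$
The numbers $A_j(k)=\sup_y\|D^jh_{k,y}\|$ are finite, and the chain rule gives
$$
A_j(k)\le\|L^{-1}|_{E^s}\|\,\kappa^jA_j(k)+C_j\sum_{i<j}A_i(k).
$$
For large $j$ the first coefficient is less than $1/2$. The interpolation inequalities $A_i\le\e A_j+C_\e A_0$, $i<j$, then bound $A_j(k)$ independently of $k$. Passing to the limit, we see that $h$ is uniformly $\Ci$ along the stable foliation of $f$. The same holds along the unstable foliation, so $h$ is $\Ci$ by Journ\'e's lemma.

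Since $L$ preserves the Haar volume, $|\det Dh|$ is a continuous $f$-invariant density. It is not identically zero because $h$ is onto. By the Liv\v sic--Sinai theorem \cite{LS}, an absolutely continuous invariant probability measure of a transitive $C^2$ Anosov diffeomorphism has a positive continuous density. Hence $\det Dh$ does not vanish, and $h$ is a diffeomorphism. This gives closedness. \qed

\end{document}
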